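\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Pj{{\mathbb P}}
\def\Ok{{\mathcal O}}
\def\F{{\mathscr F}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sing}{sing}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Rationality and bidegree of Baum-Bott currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a holomorphic foliation of codimension $q$ on a complex manifold, let $Z$ be a compact connected component of its singular set, and let $\Phi$ be a rational homogeneous symmetric polynomial of degree $\ell>q$. Kaufmann, L\"ark\"ang and Wulcan represented the Baum-Bott residue $\res^\Phi(\F;Z)$ by a current of mixed bidegree with support on $Z$. We show that if $\ell>3q$, or if $q=1$ and $\ell\geq3$, this current can be replaced by a real current of pure bidegree $(\ell,\ell)$ with rational periods. On a projective manifold it can also be taken of order zero. For every $q\geq2$ we give projective examples where pure bidegree is impossible for $\ell=q+1$, and examples where the residue is irrational for any given $\ell$ with $q+2\leq\ell\leq2q$. In particular, the Baum-Bott rationality conjecture is true in codimension one and false in every higher codimension.
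\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a holomorphic foliation of codimension $q\geq1$ on a complex manifold $M$ of dimension $n$, with normal sheaf $N\F$. To a compact connected component $Z$ of the singular set $\sing\F$ and a homogeneous symmetric polynomial $\Phi\in\C[z_1,\ldots,z_n]$ of degree $\ell$, $q<\ell\leq n$, Baum and Bott \cite{BB} attached a residue
\[
\res^\Phi(\F;Z)\in H_{2n-2\ell}(Z,\C).
\]
If $M$ is compact, the corresponding classes $\Res^\Phi(\F;Z)\in H^{2\ell}(M,\C)$ add up to $\Phi(N\F)$.

Kaufmann, L\"ark\"ang and Wulcan \cite[Theorems~1.1 and~6.1]{KLW1} proved that the residue is represented by a closed pseudomeromorphic current $R^\Phi_Z$ with support on $Z$. They assumed that $N\F$ has a locally free resolution, and they removed this assumption in \cite{KLW2}. Their current is a sum of components of bidegree $(\ell+j,\ell-j)$, $j\geq0$, and its periods are complex numbers. It is natural to ask for a representative that looks more like a cycle: one of pure bidegree, with rational periods if $\Phi$ has rational coefficients.

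For $\ell=q+1$ the residue can vary continuously with the foliation. For $\ell\geq q+2$ it is rigid, and the \emph{rationality conjecture} of \cite{BB} asserts that it is rational when $\Phi$ is. The conjecture has been confirmed for special types of singularities by Suwa \cite{Su1}, Brasselet and Suwa \cite{BS}, and recently Corr\^ea and Seade \cite{CS}. Concerning the bidegree, Barbassa \cite{Ba} studied whether residues on projective manifolds are classes of algebraic cycles with complex coefficients, and proved that they are when $q=1$.

Our main result gives such representatives, with no assumption on the singularities.

\begin{thm}\label{thm:main}
Let $\F$ be a holomorphic foliation of codimension $q$ on a complex manifold $M$ of dimension $n$, let $Z$ be a compact connected component of $\sing\F$, and let $\Phi\in\Q[z_1,\ldots,z_n]$ be homogeneous and symmetric of degree $\ell\leq n$. Assume that
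\[
\ell>3q,\qquad\text{or}\qquad q=1\ \text{ and }\ \ell\geq3.
\]
Then $\res^\Phi(\F;Z)\in H_{2n-2\ell}(Z,\Q)$. It is represented by a real closed current $P^\Phi_Z$ of bidegree $(\ell,\ell)$ with support on $Z$, and $R^\Phi_Z-P^\Phi_Z=dN$ for a current $N$ with support on $Z$.

If $M$ is projective, then $P^\Phi_Z$ can be chosen pseudomeromorphic and of order zero. If in addition $q=1$, it can be chosen as the current of integration along a cycle with rational coefficients.
\end{thm}

By linearity, pure representatives exist in the same degrees for complex $\Phi$. In codimension one the theorem covers the whole range of the conjecture. In higher codimension, both of its conclusions fail in low degrees. Let $e_1=z_1+\cdots+z_n$.

\begin{thm}\label{thm:irr}
Assume that $q+2\leq\ell\leq2q$ and $n\geq\ell$. Then there is a foliation $\F$ of codimension $q$ on a projective manifold of dimension $n$, and a smooth connected component $Z$ of $\sing\F$, such that $\res^{e_1^\ell}(\F;Z)$ is not rational.
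\end{thm}

The smallest example lives on a $\Pj^2$-bundle over an abelian surface and has residue $91-12/\sqrt5$. The conjecture is sometimes stated only for $\ell<n$, cf.\ \cite{CS}; the theorem covers that version too.

\begin{cor}
The Baum-Bott rationality conjecture holds for all foliations of codimension $q$ if and only if $q=1$.
\end{cor}

\begin{thm}\label{thm:type}
For every $q\geq2$ there is a foliation $\F$ of codimension $q$ on a projective manifold, and a smooth connected component $Z$ of $\sing\F$, such that $\Res^{e_1^{q+1}}(\F;Z)$ is a nonzero class of Hodge type $(q+2,q)$. In particular, the residue is not represented by any closed current of bidegree $(q+1,q+1)$.
\end{thm}

Thus the mixed bidegree in \cite{KLW1,KLW2} cannot be avoided in general, and the algebraicity theorem of \cite{Ba} does not extend to any codimension $q\geq2$.

We do not determine the exact threshold when $q\geq2$. We expect that residues are rational whenever $\ell>2q$, but in the range $2q<\ell\leq3q$ we prove this only for the polynomials in Proposition~\ref{prop:high}. For $\Phi=e_1^\ell$, the only degree in which rationality is left undecided is $\ell=2q+1$. We also do not know whether pure bidegree can fail for $\ell\geq q+2$.

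\smallskip

In high degrees we combine the Nash residues of Sert\"oz \cite{Se} and Brasselet and Suwa \cite{BS} with the observation that a product of two localized classes does not depend on how the factors are localized. This misses the case $q=1$, $\ell=3$, which is the most delicate one. There we show that, up to a rational class, the residue is a cycle of codimension three whose multiplicities are sums of antisymmetric symbols attached to separatrices. These sums are rational by a reciprocity law, which we derive from Cano's reduction of singularities in dimension three \cite{Ca}. The examples in Theorem~\ref{thm:irr} use degenerate irrational classes on an abelian variety, a source of irrationality familiar from the work of Cutkosky \cite{Cu} on Zariski decompositions.

\smallskip

Section~\ref{sec:prelim} contains background on localized classes. Rationality is proved in Section~\ref{sec:high} for high degrees and in Section~\ref{sec:one} for codimension one. In Section~\ref{sec:currents} we construct the currents $P^\Phi_Z$. Theorems~\ref{thm:irr} and~\ref{thm:type} are proved in Section~\ref{sec:ex}, which is independent of Sections~\ref{sec:high}--\ref{sec:currents}.

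\section{Foliations and localized characteristic classes}\label{sec:prelim}

\subsection{Conventions}

A foliation is an involutive coherent subsheaf $T\F\subset TM$ such that $N\F=TM/T\F$ is torsion free. The set $\sing\F$, where $N\F$ is not locally free, has codimension at least two.

If $S$ is an analytic subset of a manifold $X$ of dimension $n$, we identify $H^k_S(X)=H^k(X,X\setminus S;\C)$ with the Borel-Moore homology of $S$ in degree $2n-k$. If $S$ is compact and $U$ is a regular neighborhood of it, this group is also $H^k_c(U,\C)$. In this sense a closed current with support on $S$ represents a class on $S$.

For numbers or classes we write $a\equiv b$ if $a-b$ is rational. We fix a $\Q$-linear map
\[
\rho:\C\to\Q,\qquad\rho(1)=1,
\]
and let it act on the coefficients of cycles and classes.

\subsection{Localization}

We refer to \cite{BB,Su2} for the following facts. Let $\F$ be a foliation of codimension $q$ that is regular on $X\setminus S$. A $(1,0)$-connection on $N\F|_{X\setminus S}$ is \emph{basic} if it is given by the Lie bracket along $T\F$. Its characteristic forms of degree $\ell>q$ vanish. Hence, if $Q$ is a vector bundle on $X$ that extends $N\F|_{X\setminus S}$, then $\Phi(Q)$ has a canonical lift
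\[
\nu^\Phi(Q)\in H^{2\ell}_S(X).
\]
It is represented by the characteristic form of any connection on $Q$ that is basic outside a small neighborhood of $S$. Clearly
\begin{equation}\label{eq:mult}
\nu^{\Psi\Phi}(Q)=\Psi(Q)\smile\nu^\Phi(Q).
\end{equation}

In the same way, a line bundle $L$ that extends $\det N\F|_{X\setminus S}$ has lifts $\nu^\ell(L)$ of $c_1(L)^\ell$ for $\ell>q$. Here a $(1,0)$-connection on $L$ is basic if, in a frame of $L^*$ given by a $q$-form $\omega_0$ defining $\F$, the form $\theta$ of the dual connection satisfies
\begin{equation}\label{eq:theta}
d\omega_0=\theta\wedge\omega_0.
\end{equation}
Since \eqref{eq:theta} is preserved under pullback, so are the classes $\nu^\ell(L)$. Taking determinants in the definition of the Baum-Bott residue, one gets, in a neighborhood of $Z$,
\begin{equation}\label{eq:det}
\res^{e_1^\ell}(\F;Z)=\nu^\ell(\det N\F).
\end{equation}

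\begin{lma}\label{lma:twist}
If $E$ is a divisor with support in $S$, then $\nu^\ell(L(E))\equiv\nu^\ell(L)$.
\end{lma}

\begin{proof}
Choose connections on $L$ and $L(E)$ that agree and are basic outside a neighborhood of $S$. Their first Chern forms differ by a form representing $[E]\in H^2_S(X)$. Hence the two classes differ by $[E]$ times an integral polynomial in $c_1(L)$ and $[E]$.
\end{proof}

\subsection{The Nash modification}

Let $U$ be a small neighborhood of $Z$. Resolving the closure of the graph of $T\F$ in the Grassmann bundle of $TU$, we get a smooth proper modification $\pi:Y\to U$ that is an isomorphism over $U\setminus Z$. It carries a quotient bundle $Q$ of $\pi^*TU$, of rank $q$, that extends $N\F|_{U\setminus Z}$. If $M$ is projective we do this globally, with $Y$ projective.

\begin{prop}[\cite{Se,BS}, {\cite[Section~3.2]{Ba}}]\label{prop:nash}
If $\Phi$ is rational of degree $\ell>q$, then
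\[
\res^\Phi(\F;Z)\equiv\pi_*\nu^\Phi(Q)\quad\text{in }H_{2n-2\ell}(Z,\C).
\]
If $M$ is projective, the difference is the class of an algebraic cycle on $Z$ with rational coefficients.
\end{prop}

Let us recall the reason for the first statement. The residue is defined by connections on a real analytic resolution $E_\bullet$ of $N\F$, with $E_0=TU$, that are compatible with a basic connection away from $Z$. The complex $\pi^*E_\bullet\to Q$ is exact outside $\pi^{-1}Z$. So the total Chern forms satisfy $\pi^*c(E_\bullet)=c(Q)\wedge(1+\gamma)$, where $\gamma$ has compact support and represents the Chern classes of an element of $K(Y,Y\setminus\pi^{-1}Z)$. One concludes as in Lemma~\ref{lma:twist}, using that $\pi_*\pi^*$ is the identity.

\section{Residues of high degree}\label{sec:high}

We say that $\Phi$ is \emph{decomposable} if $\Phi(z_1,\ldots,z_q,0,\ldots,0)$ is a sum of products $\Phi_1\Phi_2$, where $\Phi_1$ and $\Phi_2$ are rational homogeneous symmetric polynomials, both of degree $>q$.

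The polynomial $e_1^\ell$ is decomposable if $\ell\geq2q+2$. \emph{Every rational $\Phi$ of degree $\ell>3q$ is decomposable.} To see this, take a monomial of degree $\ell$ in the elementary symmetric polynomials $e_1,\ldots,e_q$, and collect factors until the degree first exceeds $q$. It is then at most $2q$, so the remaining factors have total degree $>q$.

\begin{prop}\label{prop:high}
If $\Phi$ is decomposable, then $\res^\Phi(\F;Z)$ is rational. If moreover $M$ is projective, then
\begin{equation}\label{eq:hodge}
\res^\Phi(\F;Z)=\sum_i(g_i)_*\gamma_i,
\end{equation}
where the $g_i:V_i\to Z$ are finitely many morphisms from projective manifolds and $\gamma_i$ is a rational Hodge class on $V_i$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:nash} it is enough to consider $\nu=\nu^{\Phi_1\Phi_2}(Q)$. Let $S=\pi^{-1}(\sing\F)$, let $j:H^\bullet_S(Y)\to H^\bullet(Y)$ be the natural map, and let $\nu_i=\nu^{\Phi_i}(Q)$, so that $j\nu_i=\Phi_i(Q)$. Recall that $ja\smile b=a\smile jb$ for $a,b\in H^\bullet_S(Y)$. If $\xi\in H^\bullet_S(Y)$ is \emph{any} class with $j\xi=\Phi_2(Q)$, then by \eqref{eq:mult}
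\begin{equation}\label{eq:swap}
\nu=\nu_1\smile\Phi_2(Q)=\nu_1\smile j\xi=j\nu_1\smile\xi=\Phi_1(Q)\smile\xi.
\end{equation}
Since $\Phi_2(Q)$ is rational, we may take $\xi=\rho(\nu_2)$. Hence $\nu$ is rational.

Now let $Y$ be projective and let $f_i:V_i\to S$ be resolutions of the irreducible components of $S$. The Hodge class $\Phi_2(Q)$ vanishes on $Y\setminus S$, so it lies in the image of the Gysin map $\bigoplus H^\bullet(V_i,\Q)\to H^\bullet(Y,\Q)$ by \cite[Corollaire~8.2.8]{De}. Polarizable Hodge structures are semisimple, and thus $\Phi_2(Q)$ is the image of rational Hodge classes $\alpha_i$. Taking $\xi=\sum(f_i)_*\alpha_i$ in \eqref{eq:swap}, we get
\[
\nu=\sum_i(f_i)_*\big(f_i^*\Phi_1(Q)\smile\alpha_i\big).
\]
Keeping the terms over $Z$ and applying $\pi_*$ gives \eqref{eq:hodge}.
\end{proof}

\section{Foliations of codimension one}\label{sec:one}

In this section we prove the following.

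\begin{thm}\label{thm:one}
If $q=1$ and $\Phi$ is rational of degree $\ell\geq3$, then $\res^\Phi(\F;Z)$ is rational.
\end{thm}

A foliation of codimension one is given by an integrable $1$-form $\omega$, with values in $L=\det N\F$, that vanishes exactly on $\sing\F$. For dimension reasons
\[
\nu^2(L)=\sum_V\beta_V[V],
\]
where $V$ runs over the irreducible components of $\sing\F$ of codimension two and $\beta_V\in\C$. Since $Q$ is a line bundle, Proposition~\ref{prop:nash} shows that $\res^\Phi\equiv\Phi(1,0,\ldots,0)\res^{e_1^\ell}$. By \eqref{eq:mult} and \eqref{eq:det} it is therefore enough to prove that
\[
\nu^3(L)=c_1(L)\frown\sum_V\beta_V[V]
\]
is rational.

\subsection{Separatrices and their symbols}\label{sub:symbol}

A singularity of a plane vector field is \emph{reduced} if its eigenvalues satisfy $\lambda_1\neq0$ and $\lambda_2/\lambda_1\notin\Q_{>0}$. It then has exactly two formal separatrices. They are smooth and tangent to the eigendirections.

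We call a point of $V$ \emph{elementary} if the restriction of $\omega$ to some smooth surface through it defines a reduced singularity. Near such a point $\F$ is the product of this plane foliation with a ball. If $\lambda_1+\lambda_2\neq0$, this is Kupka's theorem \cite{Ku}. If $\lambda_2\neq0$, write $\omega=a\,dx+b\,dy+\sum c_j\,dz_j$, where the surface is $\{z=0\}$. Then $a$ and $b$ generate the ideal of $V$, so $c_j=a_ja+b_jb$, and the tangent vector fields $\partial_{z_j}-a_j\partial_x-b_j\partial_y$ give the product structure. This argument only uses that the linear part is not nilpotent. It follows that the set $V^\circ$ of elementary points is either empty or the complement of a proper analytic subset of $V$. Assume that it is not empty.

Let $\overline V^\circ\to V^\circ$ be the double cover given by the choice of a separatrix. Along $\overline V^\circ$ the separatrices form a formal hypersurface $H$, in which $V$ has a local equation $t=0$. Let $T$ be the normal bundle of $V$ in $H$. The tangent spaces of $V$ and $H$ depend algebraically on the $1$-jet of $\omega$. Resolving the closure of this family of flags, we get a manifold $\overline V\supset\overline V^\circ$, proper over $V$, to which $T$ extends.

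For a local defining form $\omega_0$, equation \eqref{eq:theta} determines a closed meromorphic form $\theta$ on $H$, with poles along $t=0$. Locally
\begin{equation}\label{eq:G}
\theta=\mu\,\frac{dt}{t}+dG,
\end{equation}
where $G$ is a formal Laurent series in $t$ with holomorphic coefficients, unique up to a constant. The number $\mu$ is constant on each component of $\overline V$. It is the variation index of \cite{KS}, and it differs from the Camacho-Sad index by an integer. The indices $\mu,\mu'$ of the two separatrices satisfy
\begin{equation}\label{eq:beta}
\beta_V\equiv\mu+\mu'.
\end{equation}
Indeed, $\beta_V$ is the Baum-Bott index of the plane singularity. If $\lambda_2\neq0$, then $\mu=1+\lambda_2/\lambda_1$, $\mu'=1+\lambda_1/\lambda_2$, and $\beta_V=\mu+\mu'$. For the formal saddle-node $x^{k+1}\partial_x+y(1+\lambda x^k)\partial_y$ we have $\mu=1$, $\mu'=k+1+\lambda$, and $\beta_V=2k+2+\lambda$.

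Consider a disc $\Delta\to\overline V$ that maps $\Delta\setminus\{0\}$ into $\overline V^\circ$. Choose $\omega_0$ and $t$ along it so that they give frames of $L^*$ and $T^*$ on all of $\Delta$. Let $2\pi i\alpha$ be the increment of $G$ along a positive loop around $0$. The \emph{symbol} of the disc is
\[
\{\mu,\alpha\}=\mu\,\rho(\alpha)-\rho(\mu)\,\alpha.
\]
This expression is $\Q$-bilinear and antisymmetric, and $\{\mu,1\}\equiv\mu$. Another extension of $T$ changes $\alpha$ by an integer multiple of $\mu$, and so it gives the same symbol.

\begin{lma}\label{lma:symbol}
On each component of $\overline V$ there is a divisor $\boldsymbol\alpha$ with complex coefficients, supported outside $\overline V^\circ$, whose intersection number with any disc as above is $\alpha$. It satisfies
\[
\mu\,c_1(L)\equiv\big[\{\mu,\boldsymbol\alpha\}\big]\quad\text{in }H^2(\overline V,\C),
\]
where the symbol is applied to the coefficients of $\boldsymbol\alpha$.
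\end{lma}

\begin{proof}
Cover $\overline V^\circ$ by small balls, with choices $\omega_i,t_i,G_i$ on each, and write $\omega_j=e^{a_{ij}}\omega_i$ and $t_j=e^{b_{ij}}t_i$ on $H$. Since $\theta_j=\theta_i+da_{ij}$, the quantities
\[
G_j-G_i-a_{ij}+\mu b_{ij}
\]
are constants. They trivialize the \v Cech cocycle of $c_1(L)-\mu c_1(T)$ over $\overline V^\circ$. This gives a lift $\boldsymbol\alpha$ of that class to $H^2(\overline V,\overline V^\circ;\C)$, which is the space of complex divisors supported outside $\overline V^\circ$. The construction commutes with restriction to a disc. There the degree of the lift is the increment of $G/2\pi i$, as in the residue theorem for a flat connection on $L^*$. We obtain
\[
c_1(L)=\mu\,c_1(T)+[\boldsymbol\alpha],\qquad\text{and hence}\qquad c_1(L)=\rho(\mu)\,c_1(T)+[\rho\boldsymbol\alpha].
\]
Eliminating $c_1(T)$ gives $(\mu-\rho(\mu))\,c_1(L)=[\mu\,\rho\boldsymbol\alpha-\rho(\mu)\boldsymbol\alpha]$.
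\end{proof}

After shrinking $V^\circ$ if necessary, the symbols and Lemma~\ref{lma:symbol} also make sense for the $L(E)$-valued form $s\omega$, where $s$ defines an effective divisor $E$ that does not contain $H$. Then $\theta$ is replaced by $\theta+ds/s$, and $\mu$ changes by an integer.

\subsection{A reciprocity law in dimension three}

We use Cano's theorem \cite{Ca}. \emph{Let $\Sigma$ be a germ of a smooth threefold along a compact analytic set, with a foliation of codimension one. Then there is a finite composition $p:\widehat\Sigma\to\Sigma$ of blow-ups with smooth centers such that the transformed foliation has only simple singularities.}

We need the following properties of a simple singular point, see \cite{Ca,CC}. There are formal coordinates $x_1,x_2,x_3$ and $\tau\in\{2,3\}$ such that the invariant formal surfaces are the $\{x_i=0\}$ with $i\leq\tau$. The singular set is the union of their pairwise intersections. The points with $\tau=2$ are elementary, and the \emph{triple points}, where $\tau=3$, are isolated.

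In a germ along a compact set $K$, an irreducible curve is either a compact curve in $K$ or a branch $C$ through a point of $K$. If $S$ is the union of $K$ and finitely many branches, then
\begin{equation}\label{eq:split}
H^4_S(\Sigma)=H_2(K,\C)\oplus\bigoplus_C\C\,[C],
\end{equation}
and this splitting is defined over $\Q$. If the points of $C\setminus K$ are elementary singularities, then $\overline C$ consists of one or two discs, each of which has a symbol.

\begin{prop}\label{prop:recip}
Let $\Sigma$ be a germ of a smooth threefold along a compact analytic set $K$. Let $\omega$ be an integrable $1$-form, with values in a line bundle $L$, whose zeros outside $K$ have dimension at most one. Assume that each point outside $K$ either is an elementary singularity, or has a neighborhood where $\omega=u\,df$ with $u$ nonvanishing. Let $\xi_K\in H_2(K,\C)$ be the first component of $\nu^2(L)$ in \eqref{eq:split}. Then
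\begin{equation}\label{eq:recip}
\langle c_1(L),\xi_K\rangle+\sum\{\mu,\alpha\}\equiv0,
\end{equation}
where the sum runs over the discs attached to the branches of elementary singularities.
\end{prop}

\begin{proof}
Take $p$ as in Cano's theorem. Write the divisorial zeros of $p^*\omega$ as $E'+E''$, where $E'$ is compact and no component of $E''$ is compact. The transformed foliation $\widehat\F$ is defined by a form with values in $\widehat L=p^*L(-E'-E'')$.

In this proof $\Gamma$ runs over the components of the curves $\overline V$, for all irreducible curves $V\subset\sing\widehat\F$, and $\widehat\mu_\Gamma$ is the corresponding index of $\widehat\F$. By \eqref{eq:beta}, $\nu^2(\widehat L)\equiv\sum\widehat\mu_\Gamma[\Gamma]$. Choose $S$ in \eqref{eq:split} so that it contains the zeros of $\omega$ and the image of the exceptional set. Lemma~\ref{lma:twist} gives $\nu^2(L)\equiv p_*\nu^2(\widehat L)$, and hence
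\begin{equation}\label{eq:compact}
\langle c_1(L),\xi_K\rangle\equiv\sum_{\Gamma\text{ compact}}\widehat\mu_\Gamma\deg_\Gamma p^*L.
\end{equation}

\emph{Step 1: the divisor $E''$.} By the assumption on the zeros of $\omega$, each component $H$ of $E''$ is exceptional and is mapped onto a branch. In particular, $p^*L$ has degree zero on the compact curves in $H$.

Moreover $H$ is invariant. If $\omega=u\,df$ near the general point of $p(H)$, then $d(f\circ p)$ vanishes along $H$, so $H$ lies in a level set of $f\circ p$. Otherwise $p^*\omega$ is, near a general point of $H$ and up to a unit, the pullback of a reduced plane singularity by a dominant map $h$ with $h(H)=0$. If $H$ were not invariant, the leaves crossing it would fill an open set. They would all be mapped by $h$ into the separatrices, which is impossible.

\emph{Step 2: cancellation at the triple points.} Call $\Gamma$ \emph{ordinary} if its separatrix is not a component of $E''$, and let $\sum'$ denote a sum over ordinary curves. Along these curves we take the symbols of $p^*\omega$ divided by the equation of $E'$. This form has values in $A=p^*L(-E')$. By Step~1, the components of $E''$ through a singular point are among the surfaces $\{x_i=0\}$, $i\leq\tau$. Thus $\alpha=0$ except at triple points.

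At a triple point, suppose that $\{x_1=0\}$ is not in $E''$. On this surface $\theta$ is a closed formal form with poles along $x_2x_3=0$, so
\[
\theta=\mu_2\frac{dx_2}{x_2}+\mu_3\frac{dx_3}{x_3}+dG,\qquad G\in\C[[x_2,x_3]][1/x_2x_3].
\]
The two singular branches in the surface therefore have the symbols $\{\mu_2,\mu_3\}$ and $\{\mu_3,\mu_2\}$, which cancel.

To justify the use of formal coordinates, take convergent coordinates in which a branch is $\{x=t=0\}$ and the surface is $x=\sum_{j\geq1}h_j(z)t^j$. Then $h_1$ is the slope of an eigendirection. Since the transversal singularity is reduced, the other $h_j$ are determined recursively by rational operations on the Taylor coefficients of the defining form along the branch. So the $h_j$ converge, and they define the separatrix along the punctured branch that was used in \eqref{eq:G}.

Summing all symbols, and applying Lemma~\ref{lma:symbol} on the compact curves, we get
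\begin{equation}\label{eq:A}
\sideset{}{'}\sum_{\Gamma\text{ compact}}\widehat\mu_\Gamma\deg_\Gamma A+\sideset{}{'}\sum_{\Gamma\text{ disc}}\{\mu,\alpha\}_A\equiv0.
\end{equation}

\emph{Step 3: removing $E'$.} On a disc $\Gamma$, passing from $A$ to $p^*L$ leaves $\mu$ unchanged and adds $E'\cdot\Gamma$ to $\alpha$. So \eqref{eq:A} becomes
\begin{equation}\label{eq:P}
\sideset{}{'}\sum_{\Gamma\text{ compact}}\widehat\mu_\Gamma\deg_\Gamma p^*L+\sideset{}{'}\sum_{\Gamma\text{ disc}}\{\mu,\alpha\}_{p^*L}\equiv\sideset{}{'}\sum_\Gamma\widehat\mu_\Gamma\,E'\cdot\Gamma.
\end{equation}
We claim that the right hand side is rational. The same sum over all $\Gamma$ is congruent to $E'\cdot\nu^2(\widehat L)=E'\cdot c_1(\widehat L)^2$, which is an integer since $E'$ is compact. Next, let $H$ be a component of $E''$. The sum $\sum\widehat\mu_\Gamma[\Gamma]$ over the curves with separatrix $H$ is the residue divisor of the flat meromorphic connection $\theta$ on $\widehat L^*|_H$. It represents $c_1(\widehat L|_H)$, so its intersection with $E'$ is an integer too. This proves the claim.

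\emph{Step 4: conclusion.} By Step~1 the first sum in \eqref{eq:P} equals the right hand side of \eqref{eq:compact}. It remains to identify the second sum.

If a disc lies over points where $\omega=u\,df$, then $\theta=du/u$, so $\mu=0$ and its symbol vanishes. Now let $C$ be a branch of elementary singularities. Over $C\setminus K$, the map $p$ is a family of point blow-ups of transversal surfaces. Its exceptional divisors there belong to $E''$, since $\omega$ vanishes on $C$, and so they are invariant. Hence the ordinary discs over $C$ correspond exactly to the strict transforms of the separatrices along $C$. These strict transforms are mapped isomorphically onto the separatrices, and $\theta$ is preserved. So the second sum in \eqref{eq:P} is the sum in \eqref{eq:recip}.
\end{proof}

\subsection{Reduction to dimension three}

Let $U$ be a small neighborhood of $Z$. We consider smooth proper modifications $\pi:Y\to U$ that are isomorphisms over $U\setminus Z$. Let $\omega_Y$ be the form, with values in $L_Y$ and without divisorial zeros, that defines the transformed foliation $\F_Y$.

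\begin{lma}\label{lma:slice}
Let $B\subset U$ be a coordinate ball. For almost every affine map $g:B\to\C^{n-3}$, the set $\Sigma=\{g\circ\pi=0\}$ is a smooth threefold, transverse to any prescribed countable family of submanifolds. Moreover, every irreducible surface on which $\omega_Y|_\Sigma$ vanishes is mapped to a point by $\pi$.
\end{lma}

\begin{proof}
The first part is Sard's theorem. Let $y$ be a point where $\omega_Y(y)\neq0$ and $d\pi$ has rank $r\geq n-2$. Among the $g$ that vanish at $\pi(y)$, the condition that $\omega_Y(y)$ lies in the span of the $\pi^*dg_j$ has codimension at least $r-(n-3)$. This is $3$ where $\pi$ is a local isomorphism. It is at least $1$ at the general point of an exceptional divisor whose image has dimension $n-2$. So, for almost every $g$, the zeros of $\omega_Y|_\Sigma$ among such points have dimension at most one.

The remaining points lie either in a set of codimension two, which meets $\Sigma$ in dimension at most one, or over a set of dimension at most $n-3$, which meets $\{g=0\}$ in a discrete set.
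\end{proof}

A component $V$ of $\sing\F_Y$ of codimension two is \emph{horizontal} if $\dim\pi(V)=n-2$, and \emph{vertical} otherwise. The next lemma is a form of generic equireduction, cf.\ \cite{CM}.

\begin{lma}\label{lma:equi}
One can choose $Y$ so that $V^\circ\neq\emptyset$ for every horizontal component $V$.
\end{lma}

\begin{proof}
Let $Y_0=U$. Given $Y_k$, let $B_k$ be the union of the horizontal components without elementary points, and let $Y_{k+1}$ be a resolution of the blow-up of $B_k$ that does not change its smooth locus. Suppose that no $B_k$ is empty. Then some component $V$ of $Z$ is dominated by a component of $B_k$ for every $k$.

Choose $g$ so that Lemma~\ref{lma:slice} holds for all $Y_k$, with slices $\Sigma_k$, and so that $V\cap\Sigma_0$ is a nonempty curve. Let $x$ be a point of this curve outside a suitable countable set. Then, over a neighborhood of $x$ depending on $k$, the map $\Sigma_{k+1}\to\Sigma_k$ is the blow-up of the smooth curve $B_k\cap\Sigma_k$, and $\omega_{Y_k}|_{\Sigma_k}$ has no divisorial zeros. The points of $B_k\cap\Sigma_k$ are thus singular for the foliation on $\Sigma_k$. They are not elementary there, since they would then be elementary in $Y_k$.

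We get arbitrarily long chains of infinitely near singular curves over $V\cap\Sigma_0$ without elementary points. A reduction of singularities of the germ $(\Sigma_0,x)$ has to blow up each curve in such a chain, since the first one that is omitted would survive generically. This contradicts Cano's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Take $Y$ as in Lemma~\ref{lma:equi}. By Lemma~\ref{lma:twist}, $\nu^3(L)\equiv\pi_*\nu^3(L_Y)$. Let $f_V:\overline V\to Y$ be the natural map. By \eqref{eq:beta} and Lemma~\ref{lma:symbol},
\begin{equation}\label{eq:global}
\nu^3(L_Y)\equiv\sum_{V\text{ horizontal}}(f_V)_*\big[\{\mu,\boldsymbol\alpha\}\big]+\sum_{V\text{ vertical}}\beta_V\,c_1(L_Y)\frown[V].
\end{equation}
Let $W_0\subset Z$ be the image of the part of $\sing\F_Y$ that lies outside the sets $V^\circ$ with $V$ horizontal. It is an analytic set of dimension at most $n-3$. Every term on the right of \eqref{eq:global} is supported over $W_0$. So the direct image of the right hand side comes from a class
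\[
\sum_Wm_W[W]\in H_{2n-6}(W_0,\C),
\]
where $W$ runs over the components of $W_0$ of dimension $n-3$. It is enough to show that each $m_W$ is rational.

Choose $g$ as in Lemma~\ref{lma:slice}, generic also with respect to the $V$ and the $\overline V$, such that $\{g=0\}$ meets $W$ transversally at a smooth point $w$ of $W_0$. Let $\Sigma$ be the germ of the slice along $K=\pi^{-1}(w)$. A point of $\Sigma\setminus K$ is either a regular point of $\F_Y$, near which $\omega_Y=u\,df$, or a point where $\Sigma$ meets some $V^\circ$ transversally. In the second case it is an elementary singularity of $\omega_Y|_\Sigma$. Thus Proposition~\ref{prop:recip} applies to $\omega_Y|_\Sigma$.

The class $\nu^2(L_Y)$ restricts to $\sum\beta_V[V\cap\Sigma]$. Here $V\cap\Sigma$ is a union of branches if $V$ is horizontal, and it is contained in $K$ if $V$ is vertical. Hence $\xi_K=\sum_{V\text{ vertical}}\beta_V[V\cap\Sigma]$.

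Now $m_W$ is the intersection number of $\Sigma$ with the right hand side of \eqref{eq:global}. The vertical terms contribute $\langle c_1(L_Y),\xi_K\rangle$. By Lemma~\ref{lma:symbol}, the horizontal terms contribute the symbols of the discs $f_V^{-1}(\Sigma)$. Any other branch of elementary singularities of $\omega_Y|_\Sigma$ consists, outside $K$, of points where $\omega_Y=u\,df$, so its symbols vanish. Therefore $m_W$ is the left hand side of \eqref{eq:recip}, and it is rational.
\end{proof}

\section{Baum-Bott currents of pure bidegree}\label{sec:currents}

We use two known results. First, the current $R^\Phi_Z$ constructed from $(1,0)$-connections is closed, has support on $Z$, represents $\res^\Phi(\F;Z)$, and only has components of bidegree $(a,b)$ with $a\geq\ell$. See \cite[Theorem~6.1]{KLW1} and, without a global resolution, \cite[Theorem~1.2 and Section~8]{KLW2}. Second, by Poly's theorem \cite{Po}, the complex of currents with support on the compact analytic set $Z$ computes the homology of $Z$.

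\begin{proof}[Proof of Theorem~\ref{thm:main}]
The residue is rational by Proposition~\ref{prop:high} and Theorem~\ref{thm:one}. In particular it is real, so $R=R^\Phi_Z$ and $\overline R$ represent the same class. Hence
\[
R-\overline R=dT
\]
for a current $T$ of degree $2\ell-1$ with support on $Z$. Replacing $T$ by $(T-\overline T)/2$, we may assume that $\overline T=-T$. Let $N$ be the sum of the components of $T$ of bidegree $(a,b)$ with $a\geq\ell$. Then $T=N-\overline N$, so
\[
P^\Phi_Z:=R-dN
\]
is real. All its components have $a\geq\ell$. Being real of degree $2\ell$, it therefore has bidegree $(\ell,\ell)$.

Assume now that $M$ is projective. If $\ell>3q$, represent each $\gamma_i$ in \eqref{eq:hodge} by a smooth real closed form of pure bidegree, and let $P^\Phi_Z$ be the sum of the direct images of these forms. It is real, closed, of bidegree $(\ell,\ell)$, and of order zero. Each term is the projection to $M$ of a smooth form times the integration current along the graph of $g_i$, so it is pseudomeromorphic, see \cite{AW}.

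If $q=1$, the residue is the class of a cycle $\sum a_i[W_i]$ on $Z$ with complex coefficients by \cite[Theorem~A]{Ba}. Since the residue is rational, it is also the class of $\sum\rho(a_i)[W_i]$, and we take this as $P^\Phi_Z$. In both cases Poly's theorem shows that $R^\Phi_Z-P^\Phi_Z$ is $d$ of a current with support on $Z$.
\end{proof}

\section{Residues of low degree}\label{sec:ex}

In both constructions below, a neighborhood of $Z$ is the total space of a sum of two Hermitian line bundles over $Z$. Let $y_1,y_2$ be fiber coordinates, with norms $r_1,r_2$ and arguments $\phi_1,\phi_2$. Let $\chi$ be a smooth increasing function that vanishes near $0$ and equals $1$ on $[\delta,\infty)$, and set
\[
t_1=\chi(r_1),\qquad t_2=\big(1-\chi(r_1)\big)\chi(r_2).
\]
Then $t_j=0$ near $\{y_j=0\}$, and $t_1+t_2=1$ outside a compact neighborhood of $Z$. For any polynomial $h$, integration over a fiber gives
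\begin{equation}\label{eq:triangle}
\int h(t_1,t_2)\,dt_1\wedge d\phi_1\wedge dt_2\wedge d\phi_2=(2\pi)^2\int_{t_j\geq0,\ t_1+t_2\leq1}h\,dt_1\,dt_2.
\end{equation}

The foliations will be locally generated by commuting vector fields $v_k$. Let $\omega_0$ be the contraction of the coordinate volume form by these fields. Its Lie derivative along $v_k$ is $(\operatorname{div}v_k)\,\omega_0$. So a $(1,0)$-connection on $\det N\F$, with form $\vartheta$ in the frame dual to $\omega_0$, is basic if and only if
\begin{equation}\label{eq:div}
\vartheta(v_k)=-\operatorname{div}v_k\quad\text{for all }k.
\end{equation}

\subsection{Irrational residues}

\begin{proof}[Proof of Theorem~\ref{thm:irr}]
Assume first that $n=\ell$. Let $m=\ell-2$ and $k=\ell-q-1$. The assumptions on $\ell$ mean that $k\geq1$ and $2k\leq m$. Consider the symmetric $(m\times m)$-matrices
\[
H_1=\begin{pmatrix}3&1\\1&2\end{pmatrix}^{\oplus k}\oplus0_{m-2k},\qquad H_2=I.
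\]
The numbers $\lambda=(5+\sqrt5)/2$ and $\lambda'=(5-\sqrt5)/2$ are eigenvalues of $H_1$ of multiplicity $k$, and $1<\lambda'<\lambda$.

Let $A=\C^m/\Z[i]^m$, and let $L_j\to A$ be an Appell-Humbert line bundle for $H_j$. Thus $L_1\oplus L_2$ is the quotient of $\C^m\times\C^2$ by the maps
\[
z\mapsto z+\gamma,\qquad y_j\mapsto c_j(\gamma)\exp(\pi\bar\gamma^tH_jz)\,y_j,\qquad\gamma\in\Z[i]^m,
\]
for suitable constants $c_j(\gamma)$, and $r_j^2=|y_j|^2\exp(-\pi\bar z^tH_jz)$. The Chern connection of $L_j$ has connection form $\theta_j=-\pi\bar z^tH_j\,dz$. The Chern forms $x_j=\frac{i}{2\pi}d\theta_j$ satisfy
\[
P(a,b):=\int_A(ax_1+bx_2)^m=m!\det(aH_1+bI).
\]

Consider the commuting vector fields
\[
v=\lambda y_1\frac{\partial}{\partial y_1}+y_2\frac{\partial}{\partial y_2},\qquad\partial_w=\sum_iw_i\frac{\partial}{\partial z_i},\quad w\in\ker(H_1-\lambda I).
\]
The field $v$ is invariant under the lattice. Since $H_1w=\lambda w$, the element $\gamma$ maps $\partial_w$ to $\partial_w+\pi(\bar\gamma^tw)\,v$. So these fields generate an involutive sheaf on the projective manifold
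\[
M=\Pj(L_1\oplus L_2\oplus\Ok_A),
\]
which has dimension $\ell$. The sheaf is locally free of rank $k+1$, and it is a subbundle of $TM$ outside the three disjoint sections where $v$ vanishes. These have codimension two, so we get a foliation $\F$ of codimension $\ell-k-1=q$. Let $Z=\{y_1=y_2=0\}$.

Near $Z$ we have $\det N\F=L_1\otimes L_2$. The forms $\eta_j=\partial\log r_j^2=dy_j/y_j+\theta_j$ are globally defined, so
\[
\vartheta=\theta_1+\theta_2-s_1\eta_1-s_2\eta_2,\qquad s_1=\frac{\lambda+1}{\lambda}\,t_1,\quad s_2=(\lambda+1)\,t_2,
\]
defines a smooth connection on $\det N\F$. Where $t_1+t_2=1$ we have $\vartheta(v)=-(\lambda+1)$. There we also have $\vartheta(\partial_w)=0$, because $\theta_1(\partial_w)=\lambda\theta_2(\partial_w)$. By \eqref{eq:div} the connection is basic outside a compact neighborhood of $Z$. Its first Chern form is
\[
(1-s_1)x_1+(1-s_2)x_2-\frac{i}{2\pi}\big(ds_1\wedge\eta_1+ds_2\wedge\eta_2\big).
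\]
By \eqref{eq:det}, the residue in $H_0(Z,\C)=\C$ is the integral of the $\ell$th power of this form. Applying \eqref{eq:triangle}, with $a=1-s_1$ and $b=1-s_2$, we find that it equals $g(\lambda)$, where
\[
g(s)=\ell(\ell-1)\int_{-1/s}^1\int_{-sa}^1P(a,b)\,db\,da.
\]
This is an instance of Bott's residue formula \cite{Bo}.

The function $g$ is a Laurent polynomial with rational coefficients. Since $P$ is homogeneous of degree $m$,
\[
g'(s)=(\ell-1)\big(1-(-s)^{-\ell}\big)P(1,-s)=(\ell-1)!\,\big(1-(-s)^{-\ell}\big)(s^2-5s+5)^k(-s)^{m-2k}.
\]
This has no zero in the interval $(\lambda',\lambda)$, so $g(\lambda)\neq g(\lambda')$. These two numbers are conjugate in $\Q(\sqrt5)$, and hence $g(\lambda)$ is irrational.

If $n>\ell$, pull $\F$ back to $M\times\Pj^{n-\ell}$. The residue along $Z\times\Pj^{n-\ell}$ is $g(\lambda)$ times the nonzero rational class $[\{\mathrm{pt}\}\times\Pj^{n-\ell}]$.
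\end{proof}

\begin{ex}
If $q=2$ and $n=\ell=4$, then $P(a,b)=10a^2+10ab+2b^2$ and
\[
g(s)=2s^3-15s^2+30s+78+6s^{-1}-15s^{-2}+10s^{-3}.
\]
Using $\lambda^2=5\lambda-5$ we get $\res^{e_1^4}(\F;Z)=103-24\lambda/5=91-12/\sqrt5$.
\end{ex}

\subsection{Residues without representatives of bidegree $(\ell,\ell)$}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Assume first that $q=2$. Let $A$ be an abelian surface with flat coordinates $z_1,z_2$. Let $M=\Pj^1\times\Pj^1\times A$, with affine coordinates $y_1,y_2$ on the first two factors. The commuting vector fields
\[
v_1=y_1\frac{\partial}{\partial z_1}+y_2\frac{\partial}{\partial y_2},\qquad v_2=\frac{\partial}{\partial z_2}+y_1y_2\frac{\partial}{\partial y_2}
\]
define a foliation $\F$ of codimension two, generated near $y_1=\infty$ by $v_1/y_1$ and $v_2/y_1$. Its singular set is $\{0,\infty\}^2\times A$. Let $Z=\{(0,0)\}\times A$.

The forms
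\[
\eta_1=\frac{dz_1}{y_1}+y_1\,dz_2,\qquad\eta_2=\frac{dy_2}{y_2}
\]
both satisfy $\eta_j(v_1)=1=\operatorname{div}v_1$ and $\eta_j(v_2)=y_1=\operatorname{div}v_2$. By \eqref{eq:div}, $\vartheta=-t_1\eta_1-t_2\eta_2$ defines a smooth connection on $\det N\F$ over $\C^2\times A$ that is basic outside a compact neighborhood of $Z$. We have
\[
d\eta_2=0,\qquad(d\eta_1)^2=0,\qquad\eta_1\wedge d\eta_1=-2\,\frac{dy_1}{y_1}\wedge dz_1\wedge dz_2.
\]
It follows that $(d\vartheta)^4=0$ and
\[
(d\vartheta)^3=12\,t_1\,dt_1\wedge\frac{dy_1}{y_1}\wedge dt_2\wedge\frac{dy_2}{y_2}\wedge dz_1\wedge dz_2.
\]
By \eqref{eq:triangle}, the fiber integral of $(\frac{i}{2\pi}d\vartheta)^3$ is $\frac{i}{\pi}\,dz_1\wedge dz_2$. Hence $\res^{e_1^3}(\F;Z)$ is represented by the current
\[
\frac{i}{\pi}\,[Z]\wedge dz_1\wedge dz_2,
\]
which has bidegree $(4,2)$.

If $q>2$, take the product of $\F$ with the foliation by points on $\Pj^{q-2}$. Its determinant bundle is $\det N\F\otimes\det T\Pj^{q-2}$, and we equip the second factor with the Fubini-Study connection, with Chern form $c$. Then the residue of $e_1^{q+1}$ along $Z\times\Pj^{q-2}$ is the class of
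\[
\Big(\frac{i}{2\pi}d\vartheta+c\Big)^{q+1}=\binom{q+1}{3}\Big(\frac{i}{2\pi}d\vartheta\Big)^3\wedge c^{q-2}.
\]
This is a nonzero multiple of the class of $[Z\times\{\mathrm{pt}\}]\wedge dz_1\wedge dz_2$, which has type $(q+2,q)$.

In all cases the residue has nonzero pairing with the closed form $d\bar z_1\wedge d\bar z_2$. Every current of bidegree $(q+1,q+1)$ vanishes on this form, so no such current represents the residue.
\end{proof}

\begin{thebibliography}{KLW2}

\bibitem[AW]{AW} M.~Andersson and E.~Wulcan, \emph{Direct images of semi-meromorphic currents}, Ann. Inst. Fourier \textbf{68} (2018), 875--900.

\bibitem[Ba]{Ba} P.~P.~Barbassa, \emph{Baum-Bott residues and rational equivalence}, arXiv:2611.36300.

\bibitem[BB]{BB} P.~Baum and R.~Bott, \emph{Singularities of holomorphic foliations}, J. Differential Geom. \textbf{7} (1972), 279--342.

\bibitem[Bo]{Bo} R.~Bott, \emph{A residue formula for holomorphic vector-fields}, J. Differential Geom. \textbf{1} (1967), 311--330.

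\bibitem[BS]{BS} J.-P.~Brasselet and T.~Suwa, \emph{Nash residues of singular holomorphic foliations}, Asian J. Math. \textbf{4} (2000), 37--50.

\bibitem[Ca]{Ca} F.~Cano, \emph{Reduction of the singularities of codimension one singular foliations in dimension three}, Ann. of Math. \textbf{160} (2004), 907--1011.

\bibitem[CC]{CC} F.~Cano and D.~Cerveau, \emph{Desingularization of non-dicritical holomorphic foliations and existence of separatrices}, Acta Math. \textbf{169} (1992), 1--103.

\bibitem[CM]{CM} F.~Cano and J.-F.~Mattei, \emph{Hypersurfaces int\'egrales des feuilletages holomorphes}, Ann. Inst. Fourier \textbf{42} (1992), 49--72.

\bibitem[CS]{CS} M.~Corr\^ea and J.~Seade, \emph{Transverse analytic envelopes and the Baum-Bott rationality conjecture}, arXiv:2609.05197.

\bibitem[Cu]{Cu} S.~D.~Cutkosky, \emph{Zariski decomposition of divisors on algebraic varieties}, Duke Math. J. \textbf{53} (1986), 149--156.

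\bibitem[De]{De} P.~Deligne, \emph{Th\'eorie de Hodge, III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem[KLW1]{KLW1} L.~Kaufmann, R.~L\"ark\"ang and E.~Wulcan, \emph{Baum-Bott residue currents}, arXiv:2302.08887.

\bibitem[KLW2]{KLW2} L.~Kaufmann, R.~L\"ark\"ang and E.~Wulcan, \emph{Global Chern currents of coherent sheaves and Baum Bott currents}, arXiv:2404.14585.

\bibitem[KS]{KS} B.~Khanedani and T.~Suwa, \emph{First variation of holomorphic forms and some applications}, Hokkaido Math. J. \textbf{26} (1997), 323--335.

\bibitem[Ku]{Ku} I.~Kupka, \emph{The singularities of integrable structurally stable Pfaffian forms}, Proc. Nat. Acad. Sci. U.S.A. \textbf{52} (1964), 1431--1432.

\bibitem[Po]{Po} J.-B.~Poly, \emph{Sur l'homologie des courants \`a support dans un ensemble semi-analytique}, M\'em. Soc. Math. France \textbf{38} (1974), 35--43.

\bibitem[Se]{Se} S.~Sert\"oz, \emph{Residues of singular holomorphic foliations}, Compositio Math. \textbf{70} (1989), 227--243.

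\bibitem[Su1]{Su1} T.~Suwa, \emph{Residues of complex analytic foliation singularities}, J. Math. Soc. Japan \textbf{36} (1984), 37--45.

\bibitem[Su2]{Su2} T.~Suwa, \emph{Indices of vector fields and residues of singular holomorphic foliations}, Hermann, Paris, 1998.

\end{thebibliography}

\end{document}
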